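\documentclass[a4paper,10pt,reqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bDelta}{\boldsymbol{\Delta}}
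\newcommand{\bRic}{\mathbf{Ric}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\ncRCD}{ncRCD}

\begin{document}

\title{Integral bounds for the Riemann tensor under a lower Ricci bound,\\ and the second order structure of $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a lower bound on the Ricci curvature and a lower bound on the volume of a unit ball control the integral of $|\Rm|^p$ on that ball for every $p<1$, where $\Rm$ is the full Riemann tensor. The statement is false for $p=1$ in every dimension $n\ge4$. The estimate holds on all non collapsed $\RCD(K,N)$ spaces without boundary. To give it a meaning there, we show that every $\RCD(K,N)$ space, collapsed or not, has a Riemann tensor at almost every point, and that this tensor gives the fourth order term in the expansion of the squared distance.
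\end{abstract}

\tableofcontents

\section*{Introduction}

Spaces with Ricci curvature bounded below are well understood to first order. Cheeger and Colding \cite{CC96,CC97} described the Gromov--Hausdorff limits of manifolds with such a bound, and much of their theory now covers the $\RCD(K,N)$ metric measure spaces, which satisfy the bound in a synthetic sense. These spaces are rectifiable \cite{MN19} and have a well defined dimension \cite{BS20}. In the non collapsed case \cite{DPG18} their singular points are sorted into strata $\cS^0\subset\dots\subset\cS^{N-1}$ with $\dim_H\cS^k\le k$.

Cheeger and Naber \cite{CN13} made this stratification effective in order to estimate curvature. From a volume bound for the effective strata they deduced that an Einstein manifold with $|\Ric|\le n-1$ and $\vol(B_1(x))\ge v$ satisfies
\begin{equation}\tag{$*$}\label{eq:intro}
\int_{B_1(x)}|\Rm|^p\di\vol\le C(n,v,p)\qquad\text{for every }0<p<1.
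\end{equation}
Under two-sided Ricci bounds the range was later enlarged to $p<2$ in \cite{CN15} and to $p=2$ in \cite{JN21}. The volume bound needs only a lower Ricci bound. It was extended to non collapsed $\RCD$ spaces by Antonelli, Bru\`e and Semola \cite{ABS19}, and sharpened for Ricci limits in \cite{CJN21}. The curvature estimate did not follow it, because its proof uses an $\eps$-regularity theorem which fails without an upper Ricci bound.

The estimates available under a lower Ricci bound concern the Ricci tensor itself. Jiang and Naber bounded $\int|\Ric|^p$ for $p<1$, see \cite[Theorem 2.17]{Nab20}. The exponent $p=1$ is the subject of the non collapsed form of Yau's conjecture \cite[Conjecture 2.18]{Nab20}, whose K\"ahler case was proved in \cite{JL26}. A lower bound on the \emph{sectional} curvature controls the whole tensor in $L^1$, by Petrunin's theorem \cite{Pet09}. When $n\ge4$ a Ricci bound puts no algebraic constraint on the Weyl tensor, and we know of no earlier a priori estimate for it under a lower Ricci bound alone.

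On singular spaces even the existence of curvature is in question. The model result is Alexandrov's theorem that convex hypersurfaces are twice differentiable almost everywhere. For Alexandrov spaces one has Perelman's DC charts, in which the metric is of bounded variation \cite{Per94,AB18}, and a measure valued curvature tensor in the smoothable case \cite{LP24}. Ricci limits carry a Levi-Civita connection \cite{Hon14}. On $\RCD$ spaces Gigli constructed the Hessian and a Ricci measure \cite{Gig18}, and a Riemann tensor in the sense of distributions \cite{Gig19}. The last object was recently used to characterize Alexandrov spaces \cite{OAI26}, but it has no pointwise values.

We prove three results. The first, Theorem \ref{thm:riemann}, is an Alexandrov theorem for Ricci curvature. Every $\RCD(K,N)$ space has a Riemann tensor at almost every point, and Riemann's expansion
\[
\dist(y,z)^2\approx|\xi(y)-\xi(z)|^2-\tfrac13\Rm\big(\xi(y),\xi(z),\xi(z),\xi(y)\big)
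\]
holds there in suitable coordinates $\xi$, with mean error $o(r^4)$ on the ball of radius $r$. The second, Theorem \ref{thm:Lp}, says that \eqref{eq:intro} holds with no upper bound on the Ricci curvature, and on all non collapsed $\RCD(K,N)$ spaces without boundary. The third, Theorem \ref{thm:sharp}, says that the range $p<1$ is optimal when $n\ge4$, even among metrics which are $C^1$ close to the round sphere. In particular Petrunin's bound for the full tensor has no analogue for Ricci curvature.

The mechanism is the following. By Bochner's inequality the metric coefficients $\nabla u^a\cdot\nabla u^b$ have Laplacians which are finite measures. An obstacle problem shows that such a function agrees, outside a small set, with a function whose Laplacian is in $L^2$. A second use of Bochner's inequality bounds the Hessian of the latter. Hence the metric has two derivatives, of weak type $L^1$, and these determine the curvature. The volume bound of \cite{ABS19} then controls the sizes of the charts.

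Several tools are borrowed. The obstacle problem is a form of partial balayage \cite{GS94}, and its $L^1$ estimate is that of Brezis and Strauss \cite{BrSt73}. Obstacle problems were used to prove weak type bounds for Riesz transforms in \cite{OSS26}. In $\setR^n$, second order differentiability of functions with measure Laplacian goes back to Calder\'on and Zygmund \cite{CZ52}, see also \cite{APR20}. Calder\'on--Zygmund inequalities for the Hessian under a lower Ricci bound are proved in \cite{CCT21}. The stopping time argument for splitting maps is modelled on \cite{CN15,BPS21}. The counterexample rests on bounded functions whose harmonic extension has non integrable gradient, a phenomenon studied by Rudin \cite{Rud55}.

Section \ref{sec:prel} recalls the background and develops the calculus of functions with measure Laplacian. Section \ref{sec:main} states the three theorems and then proves them in order.

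\section{Preliminaries}\label{sec:prel}

Throughout, $(X,\dist,\meas)$ is an $\RCD(K,N)$ space with $N<\infty$ and $\meas$ of full support. Norms of tensors are Hilbert--Schmidt norms, repeated indices are summed, and $K^-=\max\{-K,0\}$. On a Riemannian manifold we set
\[
\Rm(U,V,W,Y)=(\nabla^2_{U,V}W-\nabla^2_{V,U}W)\cdot Y,
\]
so that $\Rm(U,V,V,U)\ge0$ on the sphere.

\subsection{Calculus on $\RCD(K,N)$ spaces}

The space is locally doubling and satisfies a local $(1,1)$-Poincar\'e inequality with dilation $2$ \cite{Raj12}. Hence the Sobolev inequality, Rellich's theorem and the Lebesgue differentiation theorem hold locally. The tangent module has constant dimension $n\le N$ \cite{BS20,GP22}. We fix a measurable orthonormal frame, which identifies tensors with Borel functions with values in tensors on $\setR^n$. The differential is local: $\di f=\di f'$ a.e. on $\{f=f'\}$.

We write $(\cdot,\cdot)_{1,2}$ for the scalar product of $W^{1,2}$ and $\bDelta$ for the distributional Laplacian. The space $D(\Delta)$ consists of the $f\in W^{1,2}$ with $\Delta f\in L^2$. A \emph{test function} is a bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. We use the following facts.

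\begin{enumerate}[(C1)]
\item \cite{Gig18,DGP21} Every $f\in D(\Delta)$ has a symmetric Hessian, and
\[
\int|\Hess f|^2\di\meas\le\int\big((\Delta f)^2+K^-|\nabla f|^2\big)\di\meas .
\]
Moreover $|\nabla f|\in W^{1,2}$, with $|\nabla|\nabla f||\le|\Hess f|$ and $|\nabla f|\di|\nabla f|=\Hess f(\nabla f,\cdot)$.

\item \cite{Sav14,Gig18} Test functions form an algebra, and the gradients of countably many of them generate the tangent module. If $f$ is a test function, then $|\nabla f|^2\in W^{1,2}$, $\bDelta|\nabla f|^2$ is a finite measure, and
\[
\bRic(\nabla f,\nabla f):=\tfrac12\bDelta|\nabla f|^2-\big(|\Hess f|^2+\nabla f\cdot\nabla\Delta f\big)\meas\ \ge\ K|\nabla f|^2\meas .
\]

\item \cite{MN19,Jia14} Let $r\le 10$. There is a test function $0\le\chi\le1$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C(K,N)$. If $h$ is harmonic on $B_r(x)$, then $|\nabla h|\le C(K,N)r^{-1}\fint_{B_r(x)}|h|\di\meas$ on $B_{r/2}(x)$. In particular, harmonic functions agree locally with test functions.

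\item \cite{GRS16} Almost every pair $(y,z)$ is joined by a unique geodesic $\gamma=\gamma^{y,z}:[0,1]\to X$. Applying the measure contraction property from $y$ for $t\ge1/2$, and from $z$ for $t\le1/2$, gives the segment inequality: for Borel $\Phi\ge0$ and $r\le1$,
\[
\fint_{B_r(x)}\fint_{B_r(x)}\int_0^1\Phi(\gamma^{y,z}_t)\di t\di\meas(y)\di\meas(z)\le C(K,N)\fint_{B_{2r}(x)}\Phi\di\meas .
\]

\item Let $u^1,\dots,u^n$ be test functions. For every $y$ and a.e. $z$, the functions $u^a\circ\gamma^{y,z}$ belong to $W^{2,1}_{\rm loc}((0,1])$. There are vectors $V_t$ at $\gamma_t$ with $|V_t|=\dist(y,z)$ such that, for a.e. $t$,
\[
(u^a\circ\gamma)'(t)=\di u^a(V_t),\qquad (u^a\circ\gamma)''(t)=\Hess u^a(V_t,V_t).
\]
This is the second order differentiation formula of \cite{GT21}. It is applied to the contraction of a ball towards $y$ on time intervals $[t_0,1]$, where the densities are bounded.
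\end{enumerate}

\subsection{Non collapsed spaces and their effective strata}

The space is $\ncRCD(K,N)$ if $\meas=\haus^N$. In that case $n=N$, and $\Delta f=\tr\Hess f$ for $f\in D(\Delta)$ \cite{Han18,DPG18}. The volume of a ball of radius $r$ is at most the volume $v_{K,N}(r)$ of the model ball. Under a uniform lower volume bound, pointed Gromov--Hausdorff limits of $\ncRCD(K,N)$ spaces are $\ncRCD(K,N)$ and volumes of balls converge \cite{DPG18}.

We say that $X$ is \emph{without boundary} if no tangent cone is a half-space. This holds for complete Riemannian manifolds, and it is preserved by non collapsed limits \cite{BNS22}.

The effective stratum $\cS^k_{\eta,r}$ is the set of $y$ such that, for each $s\in[r,1]$, the ball $B_s(y)$ is at Gromov--Hausdorff distance at least $\eta s$ from the ball of radius $s$ around the vertex of every cone $\setR^{k+1}\times C(Z)$.

\begin{theorem}[{\cite[Theorem 2.4]{ABS19}, after \cite{CN13}}]\label{thm:ABS}
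Let $X$ be $\ncRCD(K,N)$ with $\haus^N(B_1(x))\ge v>0$. Then, for $1\le k<N$, $\eta>0$ and $0<r<1/2$,
\[
\haus^N\big(\cS^k_{\eta,r}\cap B_2(x)\big)\le C(K,N,v,\eta)\,r^{N-k-\eta}.
\]
\end{theorem}

In \cite{ABS19} the result is stated on balls of radius $1/2$, with the volume bound assumed at all points. The proof uses that bound only near $x$, where it follows from the Bishop--Gromov inequality. A covering then gives the form above.

\begin{definition}\label{def:E}
Let $X$ be $\ncRCD(K,N)$ with $K\le0$. For $\delta\in(0,1/2)$ and $s>0$ we let $E^\delta_s$ be the set of $y\in X$ such that
\[
|K|s^2\le\delta\qquad\text{and}\qquad\haus^N(B_{s/\delta}(y))\ge(1-\delta)\,v_{K,N}(s/\delta).
\]
\end{definition}

By Bishop--Gromov, $E^\delta_s\subset E^\delta_{s'}$ for $s'<s$. Volume rigidity \cite{DPG18} and the existence of splitting maps \cite{BPS21,BNS22} give the following. For every $\eps>0$ there is $\delta(N,\eps)>0$ such that each $y\in E^\delta_s$ admits a harmonic map $u:B_{10s}(y)\to\setR^N$ with
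\begin{equation}\label{eq:split}
|\nabla u^a|\le C(N),\qquad
\fint_{B_{10s}(y)}\Big(\big|(\nabla u^a\cdot\nabla u^b)_{a,b}-I\big|+s^2|\Hess u|^2\Big)\di\haus^N\le\eps .
\end{equation}

\subsection{Functions whose Laplacian is a measure}

Let $\cM$ be the space of $w\in W^{1,2}$ such that $w\meas-\bDelta w$ is a finite measure, and let $\|w\|_{\cM}$ be the total variation of this measure. Approximation by compactly supported Lipschitz functions gives
\begin{equation}\label{eq:dual}
|(w,\phi)_{1,2}|\le\|w\|_\cM\|\phi\|_\infty\qquad\text{for }\phi\in W^{1,2}\cap L^\infty .
\end{equation}
By (C2) and polarization, $\nabla f\cdot\nabla f'\in\cM$ for all test functions $f,f'$.

\begin{lemma}[Truncation of the Laplacian]\label{lem:trunc}
For $w\in\cM$ and $\lambda>0$ there is $w_\lambda\in D(\Delta)$ such that
\[
\meas(\{w\ne w_\lambda\})\le\frac{\|w\|_\cM}{\lambda},\qquad
\int|\Hess w_\lambda|^2\di\meas\le(1+K^-)\,\lambda\,\|w\|_\cM .
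\]
\end{lemma}

\begin{proof}
Set $\beta_\eps(t)=\max\{-1,\min\{1,t/\eps\}\}$, and let $B_\eps\ge0$ be its primitive vanishing at $0$. Let $v_\eps\in W^{1,2}$ minimize the convex functional
\[
v\mapsto\tfrac12\|v-w\|_{1,2}^2+\lambda\int B_\eps(v)\di\meas .
\]
Comparison with $v=0$ shows that $v_\eps$ is bounded in $W^{1,2}$. With $\sigma_\eps=\beta_\eps(v_\eps)$, the Euler--Lagrange equation is
\[
(w-v_\eps,\phi)_{1,2}=\lambda\int\sigma_\eps\phi\di\meas\qquad\text{for all }\phi\in W^{1,2}.
\]
Take $\phi=\beta_{\eps'}(v_\eps)$. Then $(v_\eps,\phi)_{1,2}\ge0$, so \eqref{eq:dual} gives $\lambda\int\sigma_\eps\phi\di\meas\le\|w\|_\cM$. Letting $\eps'\to0$ we obtain $\lambda\|\sigma_\eps\|_1\le\|w\|_\cM$.

Since $|\sigma_\eps|\le1$, along a sequence $\eps\to0$ we have $\sigma_\eps\to\sigma$ weakly in $L^2$, and $v_\eps\to v$ weakly in $W^{1,2}$ and almost everywhere. The limits satisfy
\[
|\sigma|\le1,\qquad\lambda\|\sigma\|_1\le\|w\|_\cM,\qquad|\sigma|=1\ \text{ a.e. on }\{v\ne0\}.
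\]
Thus $w_\lambda=w-v$ satisfies the first estimate. It also solves $w_\lambda-\Delta w_\lambda=\lambda\sigma$, whence
\[
\|\Delta w_\lambda\|_2^2+\|\nabla w_\lambda\|_2^2\le\lambda^2\|\sigma\|_2^2\le\lambda\|w\|_\cM .
\]
The second estimate follows from (C1).
\end{proof}

The next lemma shows that the error $w-w_\lambda$ is negligible to second order at almost every point where it vanishes.

\begin{lemma}\label{lem:flat}
Let $v\in W^{1,2}$ be such that $\mu=\bDelta v$ is a Radon measure. Then at a.e. $x\in\{v=0\}$, as $r\to0$,
\[
\fint_{B_r(x)}|\nabla v|\di\meas=o(r),\qquad\fint_{B_r(x)}|v|\di\meas=o(r^2).
\]
\end{lemma}

\begin{proof}
Write $B_r=B_r(x)$. Almost every $x\in\{v=0\}$ is a density point of $\{v=0,\ \nabla v=0\}$ and satisfies $|\mu|(B_r)\le C\meas(B_r)$ for $r\le1$. Fix such a point and a small $r$. Decompose $v=h+z$, with $h$ harmonic on $B_r$ and $z\in W^{1,2}_0(B_r)$.

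We estimate $z$ as in \cite{BG89}. Let $\bar\meas=\meas/\meas(B_r)$. Testing the equation with the truncation of $z$ at height $k$ gives $\int_{\{|z|<k\}}|\nabla z|^2\di\bar\meas\le Ck$. By the Sobolev inequality, $\bar\meas(\{|z|\ge k\})\le C(r^2/k)^\theta$ for some $\theta>1$. Choosing $k=r^2t^{2/(1+\theta)}$ we get
\[
\bar\meas(\{|\nabla z|>tr\})\le \frac{Ck}{t^2r^2}+C\Big(\frac{r^2}{k}\Big)^\theta\le Ct^{-2\theta/(1+\theta)} .
\]
The last exponent is less than $-1$. Hence $\big(\fint_{B_r}|\nabla z|^q\di\meas\big)^{1/q}\le Cr$ for some $q>1$.

Let $A(r)=\fint_{B_r}|\nabla v|\di\meas$. By (C3) and the Poincar\'e inequality, on $B_{r/4}$ we have $|\nabla h|\le C\fint_{B_r}|\nabla h|\di\meas\le C(A(r)+r)$. Therefore
\[
\Big(\fint_{B_{r/4}}|\nabla v|^q\di\meas\Big)^{1/q}\le C(A(r)+r).
\]
The set $\{\nabla v\ne0\}$ has density zero at $x$, so H\"older's inequality gives $A(r/4)\le o(1)\,(A(r)+r)$. By iteration and doubling, $A(r)=o(r)$. Finally $v$ vanishes on at least half of $B_r$, so the Poincar\'e inequality yields $\fint_{B_r}|v|\di\meas\le CrA(2r)=o(r^2)$.
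\end{proof}

\subsection{Derivatives in charts}

Let $\cD^1$ be the class of Borel functions $w$ with the following property: up to a null set, $X$ is a countable union of Borel sets on each of which $w$ agrees with a function in $W^{1,2}$. By locality $\di w$ is well defined. The class $\cD^1$ is closed under smooth functions of finitely many of its elements, and the chain rule holds. Functions defined on a Borel subset are extended by zero.

A \emph{chart} is an $n$-tuple $u=(u^1,\dots,u^n)$ of test functions. We set
\[
G^{ab}=\nabla u^a\cdot\nabla u^b,\qquad U=\{\det G>0\},\qquad(g_{ab})=G^{-1}\ \text{ on }U .
\]
By (C2), countably many sets $U$ cover almost all of $X$. On $U$ the forms $\di u^a$ are a basis, and for $w\in\cD^1$ we define $\partial_aw$ by $\di w=\partial_aw\di u^a$. The Christoffel symbols $\Gamma^c_{ab}$ are defined from $g_{ab}$ and $\partial_cg_{ab}$ by the usual formula.

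Let $\cD^2$ be the class of $w\in\cD^1$ such that $\partial_aw\in\cD^1$ and $\partial_a\partial_bw=\partial_b\partial_aw$ a.e. on $U$. By the chain rule, $\cD^2$ is also closed under smooth functions of finitely many of its elements.

\begin{lemma}\label{lem:hess}
\begin{enumerate}[(i)]
\item Every $f\in D(\Delta)$ belongs to $\cD^2$, and a.e. on $U$
\begin{equation}\label{eq:hesscoord}
\Hess f=(\partial_a\partial_bf-\Gamma^c_{ab}\partial_cf)\di u^a\otimes\di u^b .
\end{equation}
\item Every $w\in\cM$ belongs to $\cD^2$. Formula \eqref{eq:hesscoord} defines a tensor $\Hess w$ which does not depend on the chart, and
\begin{equation}\label{eq:weak}
\lambda\,\meas(\{|\Hess w|>\lambda\})\le(2+K^-)\|w\|_\cM\qquad\text{for all }\lambda>0.
\end{equation}
\item The functions $g_{ab}$ belong to $\cD^2$, and so does $\partial_af$ for every test function $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
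(i) By (C1) and polarization, $\nabla f\cdot\nabla u^b\in\cD^1$ and
\[
\di(\nabla f\cdot\nabla u^b)=\Hess f(\nabla u^b,\cdot)+\Hess u^b(\nabla f,\cdot).
\]
For $f=u^1,\dots,u^n$ this is a linear system for the symmetric tensors $\Hess u^c$. As in the proof of Koszul's formula, its only solution on $U$ is $\Hess u^c=-\Gamma^c_{ab}\di u^a\otimes\di u^b$. For general $f$ we have $\nabla f\cdot\nabla u^b=G^{ab}\partial_af$. So $\partial_af\in\cD^1$, and differentiating gives
\[
\Hess f(\nabla u^b,\cdot)=G^{ab}\di(\partial_af)+\partial_af\,\Hess u^a(\nabla u^b,\cdot).
\]
This is \eqref{eq:hesscoord}. The symmetry of $\partial_a\partial_bf$ follows from that of the Hessians.

(ii) The sets $\{w=w_\lambda\}$, $\lambda\in\mathbb N$, of Lemma \ref{lem:trunc} cover almost all of $X$. By locality, the first and second derivatives of $w$ and $w_\lambda$ agree a.e. on $\{w=w_\lambda\}$, so $\Hess w=\Hess w_\lambda$ there. This proves the first two claims. Up to a null set,
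\[
\{|\Hess w|>\lambda\}\subset\{w\ne w_\lambda\}\cup\{|\Hess w_\lambda|>\lambda\},
\]
and \eqref{eq:weak} follows from Lemma \ref{lem:trunc} and Chebyshev's inequality.

(iii) The functions $G^{ab}$ and $\nabla f\cdot\nabla u^b$ belong to $\cM$, and $\partial_af=g_{ab}\nabla f\cdot\nabla u^b$.
\end{proof}

\begin{lemma}[Taylor expansion]\label{lem:taylor}
Let $w\in\cM\cup D(\Delta)$. For $x\in U$ let $P_x$ be the polynomial of degree at most two whose value and derivatives at $u(x)$ are $w(x)$, $\partial_aw(x)$ and $\partial_a\partial_bw(x)$. Then, for a.e. $x\in U$,
\begin{equation}\label{eq:taylor}
\fint_{B_r(x)}|\nabla(w-P_x\circ u)|\di\meas=o(r),\qquad\fint_{B_r(x)}|w-P_x\circ u|\di\meas=o(r^2).
\end{equation}
Moreover, the absolutely continuous part of $\bDelta w$ has density $G^{ab}\partial_a\partial_bw+\partial_aw\,\Delta u^a$ on $U$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:flat} to $w-w_\lambda$, $\lambda\in\mathbb N$. This reduces \eqref{eq:taylor} to the case $w\in D(\Delta)$.

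For a polynomial $P$ of degree at most two set $F_P=w-P\circ u$. Up to a constant it belongs to $D(\Delta)$. The quantities $|F_P|$, $|\nabla F_P|$ and $|\Hess F_P|$ are Lipschitz in $P$, with constant $C(1+|\Hess u|)\in L^1_{\rm loc}$. By approximation with rational polynomials, almost every $x$ is a Lebesgue point of these three functions for all $P$ at once.

For $F=F_{P_x}$ the three functions vanish at $x$, by \eqref{eq:hesscoord}. We apply the Poincar\'e inequality to $|\nabla F|$ on dyadic balls and use (C1):
\[
\fint_{B_r(x)}|\nabla F|\di\meas\le C\sum_{j\ge0}2^{-j}r\fint_{B_{2^{1-j}r}(x)}|\Hess F|\di\meas=o(r).
\]
The same argument applied to $F$ gives the second estimate in \eqref{eq:taylor}.

For the last claim let $\phi_r=(1-\dist(x,\cdot)/r)^+$. By \eqref{eq:taylor},
\[
\int\phi_r\di\bDelta(w-P_x\circ u)=-\int\nabla\phi_r\cdot\nabla(w-P_x\circ u)\di\meas=o\big(\meas(B_r(x))\big).
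\]
We have $\Delta(P_x\circ u)=G^{ab}(\partial_a\partial_bP_x)\circ u+\Delta u^a(\partial_aP_x)\circ u$. So the claim follows at every common Lebesgue point of $\bDelta w$, $G$ and $\Delta u$.
\end{proof}

\section{The Riemann tensor and its integrability}\label{sec:main}

\subsection{Statements and first consequences}

Given test functions $f_1,\dots,f_4$, let $Y_{ik}$ be the vector field dual to $\Hess f_i(\nabla f_k,\cdot)$, and set
\[
B(ij;kl)=\Hess(\nabla f_i\cdot\nabla f_j)(\nabla f_k,\nabla f_l)-Y_{ik}\cdot Y_{jl}-Y_{il}\cdot Y_{jk}.
\]
This is well defined by Lemma \ref{lem:hess}, since $\nabla f_i\cdot\nabla f_j\in\cM$.

\begin{theorem}\label{thm:riemann}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$ and essential dimension $n$.
\begin{enumerate}[(i)]
\item There is a Borel field $\Rm$ of algebraic curvature tensors, unique up to null sets, such that for all test functions
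\begin{equation}\label{eq:Rm}
2\Rm(\nabla f_1,\nabla f_2,\nabla f_3,\nabla f_4)=B(14;23)+B(23;14)-B(13;24)-B(24;13)\quad\text{a.e.}
\end{equation}
This function belongs to the weak space $L^{1,\infty}(\meas)$. On an open set where $X$ is a smooth Riemannian manifold, $\Rm$ is the usual tensor.

\item For a.e. $x$ there is a Lipschitz map $\xi$ from a neighbourhood of $x$ to $\setR^n$, with $\xi(x)=0$, such that as $r\to0$
\[
\fint_{B_r(x)}\fint_{B_r(x)}\Big|\dist(y,z)^2-|\xi(y)-\xi(z)|^2+\tfrac13\Rm_x\big(\xi(y),\xi(z),\xi(z),\xi(y)\big)\Big|\di\meas(y)\di\meas(z)=o(r^4).
\]

\item There is a Borel vector field $Z$ such that, for every test function $f$, we have $\Delta f=\tr\Hess f-Z\cdot\nabla f$ and $Z\cdot\nabla f\in\cD^1$. The absolutely continuous part of $\bRic(\nabla f,\nabla f)$ has density
\[
\Ric(\nabla f,\nabla f)+\nabla Z(\nabla f,\nabla f).
\]
Here $\Ric$ is the Ricci contraction of $\Rm$, and $\nabla Z(\nabla f,\nabla f):=\nabla(Z\cdot\nabla f)\cdot\nabla f-\Hess f(Z,\nabla f)$.
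\end{enumerate}
\end{theorem}

In the non collapsed case $Z=0$. Then (iii) and (C2) show that the synthetic curvature bound holds pointwise: $\Ric\ge K$ almost everywhere. We now state the a priori estimate.

\begin{theorem}\label{thm:Lp}
For $K\in\setR$, $N\ge3$, $v>0$ and $0<p<1$ there is $C=C(K,N,v,p)$ with the following property. If $(X,\dist,\haus^N)$ is a $\ncRCD(K,N)$ space without boundary and $\haus^N(B_1(x))\ge v$, then
\[
\int_{B_1(x)}|\Rm|^p\di\haus^N\le C .
\]
\end{theorem}

\begin{corollary}
Let $M^n$ be a complete Riemannian manifold with $n\ge3$, $\Ric\ge-(n-1)$ and $\vol(B_1(x))\ge v$. Then \eqref{eq:intro} holds. In particular, for all $p<1$ and $\lambda>0$,
\[
\vol\big(\{|\Rm|>\lambda\}\cap B_1(x)\big)\le C(n,v,p)\,\lambda^{-p}.
\]
\end{corollary}

The range of exponents cannot be enlarged when the dimension is at least four.

\begin{theorem}\label{thm:sharp}
Let $n\ge4$. There are smooth metrics $g_i$ on $S^n$ which converge in $C^1$ to the unit round metric and satisfy
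\[
\Ric_{g_i}\ge(n-1)g_i,\qquad\int_{S^n}|\Rm_{g_i}|\di\vol_{g_i}\to\infty .
\]
There is also a non collapsed Ricci limit space, given by a $C^1$ metric on $S^n$ which is smooth away from one point, whose Riemann tensor is not integrable.
\end{theorem}

\begin{remark}
If $X$ is allowed to have boundary, the proof of Theorem \ref{thm:Lp} gives the estimate for $p<1/2$: one applies Theorem \ref{thm:ABS} with $k=N-1$ instead of $k=N-2$. We do not decide whether $|\Rm|$ itself satisfies a weak $L^1$ bound, as its components in Theorem \ref{thm:riemann}(i) do.
\end{remark}

\subsection{Proof of Theorem \ref{thm:riemann}}

\subsubsection{Construction of the tensor}

We first check \eqref{eq:Rm} on a Riemannian manifold. Set $T_i(k;j,l)=(\nabla_{\nabla f_k}\Hess f_i)(\nabla f_j,\nabla f_l)$, which is symmetric in $j,l$. By the Leibniz rule, $B(ij;kl)=T_i(k;j,l)+T_j(k;i,l)$. So the right hand side of \eqref{eq:Rm} equals
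\[
\big[T_3(1;2,4)-T_3(2;1,4)\big]-\big[T_4(1;2,3)-T_4(2;1,3)\big].
\]
The first bracket is $\Rm(\nabla f_1,\nabla f_2,\nabla f_3,\nabla f_4)$, and the second is the same with $f_3$ and $f_4$ exchanged. This gives \eqref{eq:Rm}.

Now fix a chart $u$ on $X$. By Lemma \ref{lem:hess}(iii), at a.e. $x\in U$ the numbers $g_{ab}$, $\partial_cg_{ab}$, $\partial_d\partial_cg_{ab}$ form the $2$-jet of a smooth Riemannian metric $h_x$ defined near $u(x)\in\setR^n$. We define $\Rm$ at $x$ as the pull-back by $\di u$ of the curvature tensor of $h_x$ at $u(x)$.

Let $f$ be a test function. Both $f$ and $\partial_cf$ belong to $\cD^2$, so $\partial_a\partial_b\partial_cf$ is symmetric in all three indices. Hence the derivatives of $f$ up to order three form, at a.e. $x\in U$, the $3$-jet of a smooth function.

The operators $\partial_a$ obey the chain rule, and Hessians are given by \eqref{eq:hesscoord}. Therefore each term of \eqref{eq:Rm} is the same algebraic expression in these jets as in the smooth case, and \eqref{eq:Rm} holds a.e. on $U$.

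The right hand side of \eqref{eq:Rm} does not depend on the chart, and gradients of test functions generate the tangent module. Hence $\Rm$ is independent of the chart and is determined by \eqref{eq:Rm}. On a smooth open set it is the usual tensor, by locality. The weak $L^1$ bound follows from \eqref{eq:weak}, since $\nabla f_i\in L^\infty$ and $\Hess f_i\in L^2$. This proves (i).

To prove (iii), define $Z$ on $U$ by
\[
Z\cdot\nabla u^a=\tr\Hess u^a-\Delta u^a=-G^{bc}\Gamma^a_{bc}-\Delta u^a .
\]
These components belong to $\cD^1$. Lemma \ref{lem:taylor} and \eqref{eq:hesscoord} show that, for $w\in\cM\cup D(\Delta)$, the absolutely continuous part of $\bDelta w$ has density $\tr\Hess w-Z\cdot\nabla w$. In particular $Z$ does not depend on the chart.

Bochner's identity
\[
\tfrac12\tr\Hess|\nabla f|^2=|\Hess f|^2+\nabla f\cdot\nabla(\tr\Hess f)+\Ric(\nabla f,\nabla f)
\]
involves only the jets considered above, so it holds a.e. for test functions. Take $w=f$ and $w=|\nabla f|^2$ in the density formula, and insert the results into the definition of $\bRic$ in (C2). This gives (iii).

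\subsubsection{Expansion of the distance}

Fix a chart $u$. Let $x\in U$ be a Lebesgue point of $|\Hess u|^2$ at which \eqref{eq:taylor} holds for every $w=G^{ab}$, with polynomials $P^{ab}$. Almost every point of $U$ has these properties. Near $u(x)$ the matrix $h=(P^{ab})^{-1}$ is a smooth Riemannian metric with the same $2$-jet as $h_x$. Let $\bar\Gamma^c_{ab}$ be its Christoffel symbols and $\dist_h$ its distance.

Below, $B_r=B_r(x)$ with $r$ small, and constants may depend on $x$ and $u$. Since $u$ is Lipschitz, it maps $B_{2r}$ into a ball of radius $Cr$ around $u(x)$.

\textbf{Step 1.} We measure the failure of $u$ to be isometric and totally geodesic by
\[
e=G-P\circ u,\qquad\mathcal E^c=\Hess u^c+(\bar\Gamma^c_{ab}\circ u)\di u^a\otimes\di u^b .
\]
We claim that
\begin{equation}\label{eq:errors}
\fint_{B_{2r}}|e|\di\meas=o(r^2),\qquad\fint_{B_{2r}}|\mathcal E|\di\meas=o(r).
\end{equation}
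The first estimate, together with $\fint_{B_{2r}}|\nabla e|\di\meas=o(r)$, is \eqref{eq:taylor}.

For the second, choose $c_0>0$ so small that $G$ is uniformly positive on $B_{2r}\cap\{|e|\le c_0\}$. On this set $\Hess u^c=-\Gamma^c_{ab}\di u^a\otimes\di u^b$. The Christoffel symbols depend smoothly on $G$ and linearly on $\partial G$, so $|\mathcal E|\le C(|e|+|\nabla e|)$ there.

The rest of $B_{2r}$ has relative measure $o(r^2)$, by Chebyshev's inequality, and on it $|\mathcal E|\le C(1+|\Hess u|)$. By Cauchy--Schwarz it contributes $o(r)$ to the mean. This proves \eqref{eq:errors}.

We also note that
\begin{equation}\label{eq:isom}
\big||\di u(V)|_h^2-|V|^2\big|\le C|e|\,|V|^2\qquad\text{for all vectors $V$, a.e. on }B_{2r}.
\end{equation}
Indeed, let $J$ be the $n\times n$ matrix of $\di u$ in the orthonormal frame, so that $JJ^T=G$. Then $J^ThJ$ has the same eigenvalues as $h^{1/2}Gh^{1/2}=I+h^{1/2}e\,h^{1/2}$.

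\textbf{Step 2.} We compare $\dist$ and $\dist_h$. For a.e. pair $y,z\in B_r$ let $\gamma=\gamma^{y,z}$ and $c=u\circ\gamma$. By (C5),
\[
\ddot c+\bar\Gamma(c)(\dot c,\dot c)=\mathcal E(V_t,V_t)=:\mathsf a(t),\qquad|\mathsf a(t)|\le4r^2|\mathcal E|(\gamma_t).
\]
By (C4), $\mathsf a$ is integrable on $[0,1]$ for a.e. pair.

Let $\bar c$ be the minimizing $h$-geodesic with the same endpoints as $c$, and set $\zeta=c-\bar c$. Both curves have speed at most $Cr$, so
\[
|\ddot\zeta|\le|\mathsf a|+Cr|\dot\zeta|+Cr^2|\zeta|.
\]
Since $\zeta(0)=\zeta(1)=0$, we have $\|\zeta\|_\infty\le\|\dot\zeta\|_\infty\le\int_0^1|\ddot\zeta|\di t$. For small $r$ we can absorb the last two terms, and obtain $\|\zeta\|_{C^1}\le C\int_0^1|\mathsf a|\di t$. The $h$-speed of $\bar c$ is $\dist_h(u(y),u(z))$. Hence
\[
\big||\dot c(t)|_h-\dist_h(u(y),u(z))\big|\le C\int_0^1|\mathsf a|\di t\qquad\text{for all }t .
\]
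On the other hand, \eqref{eq:isom} and (C5) give $\big||\dot c(t)|_h-\dist(y,z)\big|\le Cr|e|(\gamma_t)$ for a.e. $t$. Integrating in $t$,
\[
\big|\dist(y,z)-\dist_h(u(y),u(z))\big|\le C\int_0^1\big(r|e|+r^2|\mathcal E|\big)(\gamma_t)\di t .
\]
By (C4) and \eqref{eq:errors}, the mean of the right hand side over $B_r\times B_r$ is $o(r^3)$. Both distances are at most $Cr$, so
\begin{equation}\label{eq:dd}
\fint_{B_r}\fint_{B_r}\big|\dist(y,z)^2-\dist_h(u(y),u(z))^2\big|\di\meas(y)\di\meas(z)=o(r^4).
\end{equation}

\textbf{Step 3.} Let $\exp$ be the exponential map of $h$ at $u(x)$. We identify its domain with $\setR^n$ through the linear isometry $\di u(x)$, and set $\xi=\exp^{-1}\circ u$. For the smooth metric $h$ and $|V|,|W|\le Cr$, the classical expansion reads
\[
\dist_h(\exp V,\exp W)^2=|V-W|^2-\tfrac13\Rm_x(V,W,W,V)+O(r^5).
\]
Together with \eqref{eq:dd}, this proves (ii).\qed

\subsection{Proof of Theorem \ref{thm:Lp}}

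We may assume that $K\le0$. We use the sets $E^\delta_s$ of Definition \ref{def:E}.

\subsubsection{Reduction to almost Euclidean balls}

The local estimate is the following lemma, which we prove in the next subsection.

\begin{lemma}\label{lem:local}
For $0<p<1$ there are $\delta>0$ and $C$, depending only on $N$ and $p$, such that for every $s>0$ and $y\in E^\delta_s$,
\[
\int_{B_s(y)\cap E^\delta_s}|\Rm|^p\di\haus^N\le Cs^{N-2p}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Let $\delta$ be given by Lemma \ref{lem:local}, and fix $0<\eta<2-2p$.

\textbf{Step 1.} We claim that for every $\delta'\in(0,1/2)$ and $0<r\le1$,
\begin{equation}\label{eq:size}
\haus^N\big(B_2(x)\setminus E^{\delta'}_r\big)\le C(K,N,v,\eta,\delta')\,r^{2-\eta}.
\end{equation}
Choose $\beta=\beta(K,N,\delta')\le\delta'/2$ so small that $|K|\beta^2\le\delta'$ and
\[
\omega_N\rho^N\ge(1-\delta'/2)\,v_{K,N}(\rho)\qquad\text{for }\rho\le\beta/\delta',
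\]
where $\omega_N$ is the volume of the Euclidean unit ball. By Theorem \ref{thm:ABS}, it is enough to find $\eta'=\eta'(K,N,v,\delta',\eta)\le\eta$ such that
\[
B_2(x)\setminus\cS^{N-2}_{\eta',r}\subset E^{\delta'}_{\beta r}\qquad\text{for all }0<r<1/2 .
\]

Suppose that there is none. Then we find spaces $X_i$ as in the statement, points $y_i\in B_2(x_i)$ and radii $s_i\le1$ with two properties. First, $y_i\notin E^{\delta'}_{\beta s_i}$. Second, $B_{s_i}(y_i)$ is $o(s_i)$-close to the ball around the vertex of a cone splitting $\setR^{N-1}$.

After rescaling by $s_i^{-1}$, a subsequence converges to a $\ncRCD(K,N)$ space without boundary. The unit ball of the limit is a ball around the vertex of a cone splitting $\setR^{N-1}$. This cone is the tangent cone at the base point, so it is $\setR^N$ or a half-space, and the half-space is excluded. By volume convergence,
\[
\frac{\haus^N(B_{\beta s_i/\delta'}(y_i))}{\omega_N(\beta s_i/\delta')^N}\to1 .
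\]
Thus $y_i\in E^{\delta'}_{\beta s_i}$ for large $i$, a contradiction.

\textbf{Step 2.} We claim that if $\delta'=\delta'(N,\delta)\le\delta$ is small enough, then
\begin{equation}\label{eq:nbhd}
y\notin E^\delta_r\quad\Longrightarrow\quad B_r(y)\cap E^{\delta'}_r=\emptyset .
\end{equation}
Indeed, let $z\in B_r(y)\cap E^{\delta'}_r$ and $R=r/\delta'$. Then $|K|r^2\le\delta'$ and $B_R(z)\subset B_{R+r}(y)$, so
\[
\frac{\haus^N(B_{R+r}(y))}{v_{K,N}(R+r)}\ge(1-\delta')\frac{v_{K,N}(R)}{v_{K,N}(R+r)}\ge1-C(N)\sqrt{\delta'}\ge1-\delta .
\]
By Bishop--Gromov, $y\in E^\delta_r$.

\textbf{Step 3.} For $r=2^{-j}$, $j\ge0$, let
\[
A_r=B_1(x)\cap E^\delta_{r/2}\setminus E^\delta_r ,
\]
and choose a maximal $r/2$-separated subset of $A_r$. The balls of radius $r/4$ around its points are disjoint, and each has volume at least $c(K,N,v)r^N$. By \eqref{eq:nbhd} they lie in $B_2(x)\setminus E^{\delta'}_r$. So by \eqref{eq:size} there are at most $Cr^{2-\eta-N}$ of them. The concentric balls of radius $r/2$ cover $A_r$, and Lemma \ref{lem:local} gives
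\[
\int_{A_r}|\Rm|^p\di\haus^N\le Cr^{2-\eta-2p}.
\]
These bounds are summable over $j$. The set $B_1(x)\cap E^\delta_1$ is covered by a bounded number of unit balls centred in it, so Lemma \ref{lem:local} controls its contribution too. The remaining points of $B_1(x)$ lie in no $E^\delta_r$, and they form a null set by \eqref{eq:size}.
\end{proof}

\subsubsection{Proof of the local estimate via splitting maps}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $\eps=\eps(N,p)>0$ be small, to be fixed below, and let $\delta=\delta(N,\eps)$ be as in \eqref{eq:split}. We drop $\delta$ from the notation.

We shall find a Borel set $F\subset B_s(y)$ and balls $B_{s_i}(y_i)$ with $y_i\in E_s$ and $s_i\le s/2$. Together they will cover $B_s(y)\cap E_s$ up to a null set, and satisfy
\begin{equation}\label{eq:step}
\int_F|\Rm|^p\di\haus^N\le C(N,p)\,s^{N-2p},\qquad\sum_is_i^{N-2p}\le\tfrac12s^{N-2p}.
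\end{equation}
This is enough. Since $E_s\subset E_{s_i}$, the construction can be repeated in each new ball. The balls of the $j$-th generation satisfy $\sum s_i^{N-2p}\le2^{-j}s^{N-2p}$. Hence their total volume tends to zero, and the integrals in \eqref{eq:step} form a convergent geometric series.

By scaling we assume $s=1$, so that $K\ge-1$. Let $u$ be the map in \eqref{eq:split}, let $G^{ab}=\nabla u^a\cdot\nabla u^b$, and set
\[
F=B_1(y)\cap\{|G-I|\le1/2\}.
\]

\textbf{Step 1.} We bound the curvature on $F$. Let $\phi=u^a\pm u^b$. By (C2), $\bDelta|\nabla\phi|^2\ge-C\haus^N$ on $B_8(y)$. Testing with a cut-off from (C3) shows that this measure has total variation at most $C(N)$ on $B_3(y)$.

Let $\chi$ be a cut-off equal to $1$ on $B_1(y)$ and supported in $B_2(y)$. Then
\[
\bDelta(\chi|\nabla\phi|^2)=\chi\bDelta|\nabla\phi|^2+\big(2\nabla\chi\cdot\nabla|\nabla\phi|^2+|\nabla\phi|^2\Delta\chi\big)\haus^N .
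\]
By \eqref{eq:split} and polarization, $\|\chi G^{ab}\|_\cM\le C(N)$.

On $F$ the vectors $\nabla u^a$ form a uniformly nondegenerate basis. So \eqref{eq:Rm} and locality give
\[
|\Rm|\le C(N)\Big(\sum_{a,b}|\Hess(\chi G^{ab})|+|\Hess u|^2\Big)\qquad\text{a.e. on }F.
\]
By \eqref{eq:weak} and \eqref{eq:split}, $\haus^N(F\cap\{|\Rm|>\lambda\})\le C(N)/\lambda$ for all $\lambda>0$. Since $\haus^N(F)\le C(N)$ and $p<1$, the first estimate in \eqref{eq:step} follows.

\textbf{Step 2.} We cover the rest. Call $z\in B_1(y)\cap E_1$ \emph{bad} if
\[
\rho^{2p}\fint_{B_\rho(z)}|\Hess u|^2\di\haus^N>\sqrt\eps\qquad\text{for some }\rho\le1/10 .
\]
Let $z\in B_1(y)\cap E_1$ be a Lebesgue point of $G$ which is not bad. We have $|\nabla G|\le C|\Hess u|$, and $\fint_{B_{1/20}(z)}|G-I|\di\haus^N\le C\eps$ by \eqref{eq:split}. The Poincar\'e inequality on the balls of radii $2^{-j}/20$ then gives
\[
|G(z)-I|\le C\eps+C\eps^{1/4}\sum_{j\ge0}2^{-j(1-p)}.
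\]
For $\eps$ small, this shows that $z\in F$.

By Vitali's lemma, the bad points are covered by balls $B_{5\rho_i}(z_i)$, where each $z_i$ is bad with radius $\rho_i$ and the balls $B_{\rho_i}(z_i)$ are disjoint. Since $z_i\in E_1$, we have $\haus^N(B_{\rho_i}(z_i))\ge\frac12\omega_N\rho_i^N$. Hence
\[
\sum_i(5\rho_i)^{N-2p}\le C\eps^{-1/2}\int_{B_2(y)}|\Hess u|^2\di\haus^N\le C(N)\sqrt\eps .
\]
For $\eps$ small this is the second estimate in \eqref{eq:step}, with $y_i=z_i$ and $s_i=5\rho_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

\textbf{Step 1.} We construct a periodic solution of the linearized problem. For an integer $J\ge1$ let
\[
f(t)=\tfrac12\operatorname{Im}\prod_{j=1}^J\big(1+\mathrm iJ^{-1/2}\cos(3^jt)\big).
\]
Then $|f|\le\frac12(1+1/J)^{J/2}<1$. An integer has at most one representation $\sum_j\eps_j3^j$ with $\eps_j\in\{0,\pm1\}$. So the Fourier coefficients of $f$ satisfy $\hat f(0)=0$ and $\hat f(3^j)=\frac14J^{-1/2}$ for $1\le j\le J$.

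Let $\kappa\ge0$ be a smooth $2\pi$-periodic function with mean $1$, supported within distance $3^{-J}$ of $2\pi\mathbb Z$. Let $a(x_1)$ and $b(x_1,x_2)$ be smooth periodic solutions of
\[
-a''=\kappa-1,\qquad-(\partial_1^2+\partial_2^2)b=\kappa(x_1)f(x_2).
\]
On $\setR^n$ consider the symmetric tensor
\[
\mathsf h=2(a+b)\di x_3^2+2(a-b)\di x_4^2 .
\]
The linearization of the curvature tensor at the Euclidean metric, in the direction $\mathsf h$, is
\[
L_{ijkl}=\tfrac12\big(\partial_i\partial_k\mathsf h_{jl}+\partial_j\partial_l\mathsf h_{ik}-\partial_i\partial_l\mathsf h_{jk}-\partial_j\partial_k\mathsf h_{il}\big).
\]
Up to symmetries, its nonzero components are $L_{i33j}=-\partial_i\partial_j(a+b)$ and $L_{i44j}=-\partial_i\partial_j(a-b)$ with $i,j\in\{1,2\}$. Its Ricci contraction is therefore
\begin{equation}\label{eq:linric}
\Ric(L)=\operatorname{diag}\big(2(\kappa-1),\ 0,\ \kappa(1+f)-1,\ \kappa(1-f)-1,\ 0,\dots,0\big)\ge-2I .
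\end{equation}

We now bound $L_{2332}=-\partial_2^2b$ from below. Let $m=3^j$ with $1\le j\le J$. The $m$-th Fourier coefficient of $b(s,\cdot)$ is
\[
b_m(s)=\hat f(m)\int_\setR\frac{e^{-m|s-s'|}}{2m}\kappa(s')\di s' .
\]
For $s\in[1/m,3/m]$ we keep only the contribution of $|s'|\le3^{-J}$, and get $b_m(s)\ge\pi e^{-4}\hat f(m)/m$. Hence, for these $s$,
\[
\frac1{2\pi}\int_0^{2\pi}|\partial_2^2b(s,t)|\di t\ge m^2b_m(s)\ge\frac{\pi e^{-4}m}{4\sqrt J}.
\]
The $J$ intervals $[1/m,3/m]$ do not overlap. Integrating over them and summing,
\begin{equation}\label{eq:linrm}
\fint_{[0,2\pi]^2}|L|\di x_1\di x_2\ge c\sqrt J,
\end{equation}
where $c>0$ is an absolute constant.

\textbf{Step 2.} We transplant this tensor to the sphere. In stereographic coordinates the round metric is $g_0=e^{2\varphi}\sum_i\di x_i^2$. Let $0\le\chi\le1$ be a nonzero smooth function supported in the unit coordinate ball. For $\tau\in(0,1)$ and $k$ large set
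\[
g=g_0+\tau k^{-2}\chi(x)\,\mathsf h(kx).
\]
For fixed $J$ and $k\to\infty$ we have $\|g-g_0\|_{C^1}=O(1/k)$, and the second derivatives of $g$ stay bounded. The coordinate formula for the curvature then gives, uniformly,
\begin{align*}
\Rm_g&=\Rm_{g_0}+\tau\chi(x)L(kx)+O(1/k),\\
\Ric_g&=(n-1)g_0+\tau\chi(x)e^{-2\varphi}\Ric(L)(kx)+O(1/k).
\end{align*}
By \eqref{eq:linric} and \eqref{eq:linrm}, for all large $k$,
\begin{equation}\label{eq:final}
\Ric_g\ge(n-1-C\tau)\,g,\qquad\int|\Rm_g|\di\vol_g\ge c\,\tau\sqrt J\int\chi\di x-C,
\end{equation}
where $c,C>0$ now depend only on $n$. Take $\tau=J^{-1/4}$, let $J\to\infty$, and choose $k=k(J)$ large enough. After multiplying by constants tending to $1$, we obtain the sequence $g_i$.

\textbf{Step 3.} Fix $\tau$ with $C\tau\le1$ in \eqref{eq:final}, and choose disjoint coordinate balls shrinking to a point. Perform the construction in each ball. In the $i$-th ball take $J$ so large that $|\Rm|$ has integral at least $1$ there. Then take $k$ so large that the perturbation has $C^1$ norm at most $2^{-i}/100$.

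The metrics obtained after finitely many steps are smooth and satisfy $\Ric\ge n-2$. They converge in $C^1$ to a metric which is smooth away from one point. This metric defines a non collapsed Ricci limit space on which $\int|\Rm|=\infty$.\qed

\end{document}
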